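\documentclass[aps,prl,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}
\begin{document}
\title{Loop erased random walk on critical percolation clusters: Existence of the fractal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that loop erased random walk (LERW) on critical site percolation clusters of the triangular lattice has a fractal dimension. Given that the origin is connected to distance $n$, the mean length of the LERW is $n^{d_f+o(1)}$ for a constant $1<d_f<1.644$. Earlier simulations put this constant near $1.217$. The ratio of the length to its mean stays away from zero and infinity, with polynomial tails. The same exponent governs the probability that a long branch of the uniform spanning tree of a cluster approaches a given point. The main step shows that this probability is multiplicative across scales, up to constants. We combine it with the recently established scaling limit of the effective resistance.
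\end{abstract}
\maketitle

A random walker on a critical percolation cluster is subdiffusive \cite{Kesten86}. Removing the loops of its path in the order of their appearance gives the loop erased random walk (LERW) \cite{Lawler}, which is also a branch of the uniform spanning tree (UST) \cite{Wilson}. The length of LERW grows with exponent $5/4$ on planar lattices \cite{Kenyon,Masson}. The exponent is also known to exist on the cubic lattice \cite{Shiraishi} and on the Sierpinski gasket \cite{HM,STW}. On supercritical clusters, the curve has its Euclidean scaling limit in two \cite{YY} and three \cite{3D} dimensions.

At the percolation threshold, Daryaei and Rouhani \cite{DR} fitted the mean length to a power law and found the exponent $1.217\pm0.0015$ on three planar lattices. As far as we know, the existence of this exponent has not been proved. The closest rigorous work is that of \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY}, building on \cite{MY}. They obtained the scaling limit of the random walk on critical clusters, and the existence of the resistance and chemical distance exponents. Cao \cite{Cao} constructed loop erased paths on resistance spaces. Neither result controls the number of steps of the LERW, which depends on all scales down to the lattice spacing.

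In this paper we prove that the exponent exists, and we determine the length up to constant factors in terms of an arm probability. The plan of combining a scaling limit with multiplicativity across scales follows Smirnov and Werner \cite{SW} and Masson \cite{Masson}. Our contribution is the multiplicativity for a spanning tree in a critical environment. To obtain it, we join two independent environments between two small vertex cuts, and then force the tree to follow two separated routes from one cut to the other.

\medskip
\emph{Model details and results}.~Sites of the triangular lattice are open independently with probability $1/2$. The \emph{open graph} is the graph induced by the open sites. Let $|x|$ be the maximum norm in lattice coordinates, and put
\[
B(x,r)=\{y:|y-x|\le r\},\quad B_r=B(0,r),\quad \partial B_r=\{|y|=r\},\quad A(r,R)=\{r\le|y|\le R\}.
\]
Radii are rounded to integers. Positive constants $c,C$ do not depend on the scales, and $\asymp$ means equality up to such constants.

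Let $\PP_n$ be the law conditioned on an open path from $0$ to $\partial B_n$. Run simple random walk on the open graph from $0$ until it hits $\partial B_n$. Let $\gamma_n$ be its loop erasure, $|\gamma_n|$ its number of sites, and $S(n)=\EE_n|\gamma_n|$.

For a finite graph, $T$ denotes the union of independent USTs of its components. By Wilson's algorithm, the tree path between two vertices is a LERW. In particular, $\gamma_n$ is the tree path from $0$ to $\partial B_n$ when $\partial B_n$ is wired, that is, identified to one vertex.

Given the open graph of $B_R$, let $V(r,R)$ be the probability that the tree path between some two sites of $\partial B_R$ meets $B_r$. Set $V(r,R)=1$ for $R\le r$, and let $v(r,R)=\EE V(r,R)$.

\begin{theorem}\label{main}
There is a constant $d_f$, with $1<d_f<1.644$, such that $S(n)=n^{d_f+o(1)}$. More precisely:

(a) $S(n)\asymp n^2v(0,n)$. For every $\delta>0$ and $1\le m\le n$,
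\[
c_\delta(n/m)^{d_f-\delta}\le S(n)/S(m)\le C_\delta(n/m)^{d_f+\delta}.
\]

(b) For all $n\ge1$ and $\lambda\ge1$,
\[
\PP_n\big(\lambda^{-1}\le|\gamma_n|/S(n)\le\lambda\big)\ge1-C\lambda^{-c}.
\]
In particular, $\log|\gamma_n|/\log n\to d_f$ in probability.

(c) For $0<\varepsilon<1$,
\[
c\,\varepsilon^{2-d_f}\le\liminf_{n\to\infty}v(\varepsilon n,n)\le\limsup_{n\to\infty}v(\varepsilon n,n)\le C\varepsilon^{2-d_f}.
\]
\end{theorem}

We use four groups of known results. Two more are stated where they are needed.

(P) \emph{Percolation} \cite{Kesten87,Nolin,SW}. We use the Russo--Seymour--Welsh (RSW) estimates, the Harris and van den Berg--Kesten inequalities, and the separation and quasi-multiplicativity of arms. The polychromatic four- and six-arm exponents are $5/4$ and $35/12$. The number of disjoint open paths of diameter at least $\varepsilon n$ in $B_n$ has an exponential tail, uniformly in $n$. If $B_R$ has open left--right crossings and all of them meet $B_r$, then $V(r,R)=1$. The four-arm estimate therefore gives
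\begin{equation}\label{apriori}
v(r,R)\ge c\,\big((r+1)/R\big)^{3/2},\qquad r<R.
\end{equation}

(T) \emph{Domination} \cite{FM,LP}. Adding edges or identifying vertices makes the restriction of $T$ to the old edges stochastically smaller. Consequently, given $T$ outside a subgraph $F$, the forest $T\cap F$ is dominated by the uniform forest of $F$. It dominates the uniform forest of $F$ with its attachment vertices wired.

(E) \emph{Hitting} \cite{LP}. Write $\cR$ and $\cC$ for effective resistance and conductance. A walk from $y$ hits a set $A$ before a vertex $z$ with probability at most $\cR(y,z)\,\cC(y,A)$.

(R) \emph{Resistance limit} \cite[Theorem 1.1]{DMMY}. List the clusters of both colors in a box of side $n$ by decreasing diameter. There are constants $q_n$ with the following property. For each $j$, the $j$th cluster, with the metric $\cR/q_n$ and its rescaled embedding in the plane, converges in law in the Gromov--Hausdorff sense to a compact metric space with a continuous embedding. The limit is local and scale covariant, with an exponent $\beta\in[3/4,4/3]$ \cite{MY}.

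A cluster in the interior of a sub-box of side $an$ is a cluster of both boxes. Comparing its two limits gives $q_{an}/q_n\to a^\beta$. Potter's bound for regularly varying sequences then yields
\begin{equation}\label{potter}
q_h\le C(h/n)^{1/2}q_n,\qquad 1\le h\le n.
\end{equation}

\medskip
\emph{Resistance estimates}.~The first lemma bounds conductances. Part (i) is a standard type of estimate for resistance metrics \cite{Kigami}.

\begin{lemma}\label{cond}
(i) Suppose a finite connected network is covered by $N$ sets of resistance diameter at most $a/16$, and $\cR(y,z)\ge a$ for all $y\in A$, $z\in B$. Then $\cC(A,B)\le4N^2/a$.

(ii) For $\varepsilon,\delta\in(0,1/2)$ there is $\Lambda$ such that, for large $s$, with probability at least $1-\delta$ every open $y\in B_{7s}$ satisfies $\cC(y,B(y,\varepsilon s)^c)\le\Lambda/q_s$.
\end{lemma}

\pf (i) Choose a point $y\in A$ in each covering set that meets $A$, and likewise points $z\in B$. The potential $f_{yz}$ with value $1$ at $y$ and $0$ at $z$ has energy at most $1/a$. It therefore varies by at most $1/4$ on each covering set. The function $\max_y\min_zf_{yz}$ is at least $3/4$ on $A$, is at most $1/4$ on $B$, and has energy at most $N^2/a$.

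(ii) The number of clusters of $B_{8s}$ with diameter at least $\varepsilon s$ is tight. By (R), their covering numbers are tight, and their embeddings are equicontinuous in probability. Apply (i). \epf

Let $Q$ be a box of side $h$. An open cluster of $Q$ is \emph{large} if its diameter is at least $h/5$. Let $D(Q)$ be the sum of the resistance diameters of the large clusters, computed inside $Q$.

A family $\cQ$ of boxes of side at least $20$ \emph{covers} $y$ if one of its boxes, of side $h$ say, contains $B(y,h/4)$. When working inside a bigger box, we intersect $B(y,h/4)$ with that box.

Let $\Gamma$ be an open path whose sites are covered and whose cluster is wider than the boxes. Each edge of $\Gamma$ then lies in a large cluster of some box. Start at the first site $y_0$. Let $y_{i+1}$ be the last site of $\Gamma$ in such a cluster containing the edge after $y_i$, and let $Q_i$ be the corresponding box. No cluster is used twice, so
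\begin{equation}\label{chain}
\cR_{Q_i}(y_i,y_{i+1})\le D(Q_i),\qquad \sum_i\cR_{Q_i}(y_i,y_{i+1})\le\sum_{Q\in\cQ}D(Q).
\end{equation}

Tail bounds of the following kind also appear in \cite{DMMY}. We derive the form we need from (R).

\begin{lemma}\label{mom}
If $Q$ has side $n$, then $X_n=D(Q)/q_n$ satisfies $\sup_n\EE X_n^p<\infty$ for every $p$.
\end{lemma}

\pf By (P) and (R), the $X_n$ are tight. Let $p\ge8$ and let $L$ be large. Cover $Q$ by $O(L^2)$ sub-boxes of side $h=n/L$, split into a bounded number of families of disjoint boxes. Each cluster of a sub-box lies in a single cluster of $Q$, so (\ref{chain}) gives $D(Q)\le\sum_{Q'}D(Q')$. By Rosenthal's inequality and (\ref{potter}),
\[
\|X_n\|_p\le C_pL^{-1/2}\big(L^2\,\EE X_h+L^{2/p}\|X_h\|_p\big).
\]
Also $\EE X_h\le t+\PP(X_h>t)^{1-1/p}\|X_h\|_p$. Choose $L$ large, and then $t$ large by tightness. This gives $\|X_n\|_p\le C+\frac12\|X_h\|_p$ for all large $n$, and induction finishes the proof. \epf

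\emph{Joining two scales}.~In the open graph of $B_R$, declare all of $B_r$ open and contract it to a vertex $o$. Let $W(r,R)$ be the probability that the tree path between some two sites of $\partial B_R$ passes through $o$. It depends only on $B_R\setminus B_r$. Set $W(R,R)=1$ and $w=\EE W$.

\begin{lemma}\label{sub}
For $r\le s\le R$ we have $V(r,R)\le V(r,s)W(s,R)$ and $W(r,R)\le W(s,R)$. Hence $v(r,R)\le v(r,s)w(s,R)$ and $v\le w$.
\end{lemma}

\pf Let $s<R$. The events defining $V(r,R)$ and $W(r,R)$ both imply that two sites of $\partial B_R$ are connected to $B_s$ but are not joined by tree edges outside $B_s$. This is a decreasing event of those edges, so by (T) its probability is at most $W(s,R)$. If $r<s$, the event for $V(r,R)$ also requires a tree path in $B_s$ between two sites of $\partial B_s$ that meets $B_r$. This is an increasing event. Given the tree edges outside $B_s$, its probability is at most $V(r,s)$ by (T). \epf

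The reverse inequality is the main difficulty. Fix $0\le r_0\le r$ and a ratio $K$. An \emph{extension} consists of a finite graph $G$ that agrees with the open graph at all sites with $|x|<Kr$, and a set $Y$ of other vertices of $G$. For an extension, define:
\begin{itemize}
\item $V_{G,Y}$, the probability that the tree path between some two points of $Y$ meets $B_{r_0}$;
\item $W_{G,Y}(\rho)$, for $r\le\rho<Kr$, the probability that such a path passes through $o$ after $B_\rho$ is opened and contracted to $o$.
\end{itemize}
Let $\kappa_\rho$ be the largest number in $[0,1]$ such that
\[
V_{G,Y}\ge\kappa_\rho W_{G,Y}(\rho)\quad\text{for every extension}.
\]
It depends only on the sites of $B_{Kr}$. Put $\hat v(r)=\max_{1\le u\le r}(u/r)^6v(r_0,u)$.

\begin{proposition}\label{glue}
There is $r_*$ such that the following holds for all sufficiently large $K=8^m$ and all $r\ge\max(r_0,r_*)$. Let $0\le\Psi_r\le\Psi_{r+1}\le\dots\le\Psi_{Kr}\le1$, where $\Psi_\rho$ is determined by the sites outside $B_\rho$. Then
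\begin{equation}\label{glueeq}
\EE\max_{r\le\rho<Kr}\kappa_\rho\Psi_\rho\ \ge\ K^{-1}\Big[v(r_0,Kr)\,\EE\Psi_r-K^{-30}\,\hat v(r)\,\EE\Psi_{Kr}\Big].
\end{equation}
\end{proposition}

\pf The parameters chosen in Steps 1 and 2, and the constants $c,C$, do not depend on $m$, $r$ or $r_0$.

\smallskip\noindent\textit{Step 1: Nice configurations.}
Let $s=8^ir$ with $0\le i<m$. For $4s\le u\le5s$, let $n_1(u)$ be the maximal number of disjoint open crossings of $A(7s-u,u)$. Let $n_2(u)$ be the same number for $A(u+1,11s-u)$. Then $n_1$ is nonincreasing and $n_2$ is nondecreasing.

Fix an integer $k$. Divide $[4s,5s]$ into $2k+1$ intervals $[t,t']$ of length $\Delta=s/(2k+1)$, which we call \emph{seams}. Take radii $\ell_0=\Delta/10$ and $\ell_{j+1}\le\ell_j/4$ for $0\le j\le4k$, all fixed fractions of $s$. Put $\ell=\ell_{4k+1}/2$ and $\ell'=\ell/4000$. Fix a family $\cQ$ of $O(\eta^{-2})$ boxes of side $\eta s\le\ell'$ that covers $A(3s/2,7s)$.

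A configuration is \emph{nice} at the seam $[t,t']$ if the following hold.
\begin{enumerate}
\item[(N1)] $n_1(t)=n_1(t')\le k$ and $n_2(t)=n_2(t')\le k$. Also $A(t+\Delta/3,t'-\Delta/3)$ contains two disjoint open circuits around $0$.
\item[(N2)] For $z\in A(2s,7s)$ and $0\le j\le4k$, if the annulus $z+A(\ell_{j+1},\ell_j)$ has four disjoint open crossings, then only one of its open clusters crosses it.
\item[(N3)] $\cC(y,B(y,\ell')^c)\le\Lambda/q_s$ for all open $y\in A(2s,7s)$.
\item[(N4)] $D(Q)\le q_s/(2\Lambda)$ for all $Q\in\cQ$.
\end{enumerate}
These conditions involve only sites with $s<|x|\le8s$.

Given $k$, we can make (N2)--(N4) as likely as we wish for all large $s$. A failure of (N2) produces four open and two closed arms. At level $j$ this has probability at most $C(s/\ell_{j+1})^2(\ell_{j+1}/\ell_j)^{5/2}$, so we choose the ratios $\ell_j/s$ successively small. We then choose $\Lambda$ by Lemma \ref{cond}. Finally, Lemma \ref{mom} and (\ref{potter}) show that (N4) fails with probability at most $C\eta^{-2}(\Lambda\eta^{1/2})^8$, so we choose $\eta$ small.

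\smallskip\noindent\textit{Step 2: Usable seams.}
Let $\omega^1,\omega^2$ be independent configurations. For a given seam, use $\omega^1$ in $B_t$, use $\omega^2$ outside $B_{t'}$, and sample fresh sites in between. The result is again critical percolation. Call the seam \emph{usable} if this configuration is nice with conditional probability at least $c_1$, given $\omega^1,\omega^2$.

Let $\delta=8^{-31}$. We choose the parameters so that, for $s\ge r_*$,
\begin{equation}\label{usable}
\PP(\text{no seam at scale $s$ is usable})\le\delta.
\end{equation}

First take $k$ so large that $n_1(4s)\le k$ in $\omega^1$ and $n_2(5s)\le k$ in $\omega^2$, except with probability $\delta/3$. By monotonicity, some seam then has both $n_1(t)=n_1(t')$ in $\omega^1$ and $n_2(t)=n_2(t')$ in $\omega^2$.

For a fixed seam, let $p_1$ be the probability of the first equality given the sites of $B_t$. Let $p_2$ be the probability of the second given the sites outside $B_{t'}$. The probability that the first equality holds while $p_1<c_0$ is at most $c_0$, and likewise for the second. Take $c_0=\delta/(12k+6)$. Except with probability $2\delta/3$, some seam then has $n_1(t)\le k$, $n_2(t')\le k$ and $p_1,p_2\ge c_0$.

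Both equalities are increasing events of the fresh sites. So is the existence of the two circuits, which has probability at least $c_2=c_2(k)$ by RSW. By Harris' inequality, (N1) has conditional probability at least $c_0^2c_2$ at this seam.

Put $c_1=c_0^2c_2/2$. By Step 1 and Markov's inequality, we can arrange that, except with probability $\delta/3$, (N2)--(N4) fail with conditional probability at most $c_1$ at every seam. This proves (\ref{usable}).

\smallskip\noindent\textit{Step 3: Two separated routes.}
Fix a nice configuration and an extension $(G,Y)$. By Menger's theorem, there is a set $\Sigma\subset A(7s-t,t)$ of $n_1(t)$ open sites that meets every open crossing of this annulus. Choose it as a function of the sites of that annulus. Choose $\Sigma'\subset A(t'+1,11s-t')$ of size $n_2(t')$ in the same way. We call the sites of $\Sigma\cup\Sigma'$ \emph{terminals}.

We split $G$ into three induced subgraphs.
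\begin{itemize}
\item $I$ consists of $\Sigma$ and the vertices joined to $B_{7s-t}$ by open paths avoiding $\Sigma$. It lies in $B_t$ and is determined by the sites there.
\item $J$ consists of $\Sigma'$ and the vertices joined, avoiding $\Sigma'$, to a vertex not in $B_{11s-t'-1}$. It avoids $B_{t'}$ and contains $Y$.
\item $M$ consists of the terminals and all remaining vertices. It lies in $A(7s-t,11s-t')$.
\end{itemize}

By (N1), there are $|\Sigma|$ disjoint open crossings of $A(7s-t',t')$. Each meets $\Sigma$, so each meets it exactly once. Let $\Gamma_x$ be the one through $x\in\Sigma$. Its inner half lies in $I$. Its outer half lies in $M$ and meets both circuits. In the same way, each $x\in\Sigma'$ has a crossing $\Gamma_x$ of $A(t+1,11s-t)$. Its outer half lies in $J$, and its inner half lies in $M$ and meets both circuits. In all cases the ends of $\Gamma_x$ are at distance at least $\Delta$ from the cut containing $x$.

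There are at most $2k$ balls $B(x,\ell/4)$ centered at terminals, and each meets at most two of the $4k+1$ annuli in (N2). Around any $z$, some annulus is therefore \emph{clear}: it meets none of these balls.

We first note the following property.
\begin{quote}
($*$) Let $x$ be a terminal. Two disjoint open paths with all four ends outside $B(x,\ell_0)$ cannot both meet $B(x,\ell)$.
\end{quote}
Otherwise a clear annulus around $x$ has four disjoint crossings. By (N2), it then connects the two halves of $\Gamma_x$ without using a terminal. This contradicts the definition of the cut.

In particular, if $x,x'$ are distinct terminals of the same cut, then $\Gamma_x$ avoids $B(x',\ell)$. Thus all terminals are more than $\ell$ apart, and $I,M,J$ have no common edges.

Now fix distinct $a,b\in\Sigma$ and distinct $a',b'\in\Sigma'$. Let $M^\circ$ be $M$ with the balls $B(x,\ell/4)$, $x\in\Sigma\setminus\{a,b\}$, removed.

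No single vertex separates $\{a,b\}$ from $\{a',b'\}$ in $M^\circ$. Indeed, a vertex misses one circuit, the outer half of one of $\Gamma_a,\Gamma_b$, and the inner half of one of $\Gamma_{a'},\Gamma_{b'}$. These two halves, stopped at that circuit, form a connection in $M^\circ$ together with it. By Menger's theorem, $M^\circ$ contains disjoint paths $P_1,P_2$ between the two pairs. Any two such paths can be \emph{prolonged}, still disjointly, by the halves of the $\Gamma$'s that lie in $I$ and $J$.

Next, no ball $B(z,\ell)$ with $z\in M$ separates the two pairs in $M^\circ$. We may assume that it meets both $P_1$ and $P_2$. Their prolongations cross a clear annulus around $z$ four times, so only one cluster crosses this annulus. Its hole contains no terminal $x$, since the two halves of $\Gamma_x$ would be connected as before. Hence both ends of $P_1$ are outside the annulus and its hole. The first and last crossings made by $P_1$ are joined inside the annulus. The joining path avoids the terminals and the removed balls, so it lies in $M^\circ$. This gives a connection that avoids $B(z,\ell)$.

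We now use a coarse form of Menger's theorem \cite[Theorem 2]{AHJKW}, also found in \cite{GP}. It states that between two vertex sets of a finite graph, either there are two paths at distance at least $d$ from each other, or one ball of radius $129d$ meets every path.

Apply it with $d=4$ to the graph on the vertices of $M^\circ$ in which two vertices are adjacent if a path in $M^\circ$ of diameter at most $\ell/1000$ joins them. A ball of radius $516$ in this graph lies in some $B(z,\ell)$, so the first alternative holds. Replace each edge of the two paths by a short path in $M^\circ$, and erase loops. We obtain paths $\Pi_a,\Pi_b$ in $M^\circ$ from $a,b$ to $\{a',b'\}$, not joined by any path in $M^\circ$ of diameter at most $\ell/1000$.

They are not joined by such a path in $M$ either. It would pass through a removed ball, and the prolongations of $\Pi_a,\Pi_b$ would violate ($*$).

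Define the \emph{corridor} of $\Pi_a$ as the set of vertices reachable from some $y\in\Pi_a$ by a path in $M\cap B(y,\ell')$, and likewise for $\Pi_b$. The two corridors are disjoint. They meet $\Sigma$ only in $a$ and in $b$, respectively.

\smallskip\noindent\textit{Step 4: The tree follows the routes.}
For a component $H$ of $I$, let $\Phi(H)$ be the probability that its UST contains a path between two terminals that meets $B_{r_0}$. Put $\Phi=\max_H\Phi(H)$. It is determined by the sites of $B_t$. Whenever $n_1(t)\le k$, (T) gives
\begin{equation}\label{VPhi}
V(r_0,Kr)\le k\Phi.
\end{equation}

Terminals of $H$ may be connected only far inside $B_s$, so we need a condition on the smaller scales. For $u=2^jr\ge200$, $j\in\mathbb Z$, fix a family $\cQ_u$ of boundedly many boxes of side $u/8$ that covers $A(3u/4,3u/2)$. These boxes lie in $\{u/2<|x|<2u\}$. For some $\lambda\ge1$, assume that
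\begin{equation}\label{inner}
D(Q)\le\lambda q_u\max(1,r/u)^{1/4}\qquad(Q\in\cQ_u)
\end{equation}
for all such $u\le s$. We claim that a nice configuration then satisfies
\begin{equation}\label{kappa}
\kappa_{t'}\ge c\lambda^{-k}\Phi.
\end{equation}

We may assume that $\Phi$ and $W_{G,Y}(t')$ are positive. Then all terminals are connected through $M$, and we restrict $G$ to their component. Let $H$ attain $\Phi$.

Each box of $\cQ$, or of $\cQ_u$ with $u\le s$, contains at most one terminal. A simple path in such a box between two vertices of $H$ therefore stays in $H$, and the same holds for $M$. So we may use (\ref{chain}) inside either graph. The bounded number of edges left uncovered near the origin contributes $O(1)$. By (N4), (\ref{inner}) and (\ref{potter}), resistances between terminals satisfy
\begin{equation}\label{res}
\cR_H\le C\lambda q_s,\qquad\cR_M\le Cq_s.
\end{equation}

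Let $Z(G)$ count spanning trees. Suppose a connected subgraph $F$ is attached to the rest of $G$ at $x_1,\dots,x_j$. Identify these vertices one at a time and use Kirchhoff's formula $\cR(x,y)=Z(G/xy)/Z(G)$. This gives
\begin{equation}\label{kirch}
\PP(T\cap F\text{ is a spanning tree of }F)=\frac{Z(F)Z(G/F)}{Z(G)}=\prod_{i=2}^j\frac{\cC_F(x_i,\{x_1,\dots,x_{i-1}\})}{\cC_G(x_i,\{x_1,\dots,x_{i-1}\})}.
\end{equation}
On this event, $T\cap F$ and $T\setminus F$ are independent USTs of $F$ and $G/F$.

Apply (\ref{kirch}) to $H\subset G$, and then to $G_1=(I\cup M)/H\subset G/H$. The numerators are bounded below by (\ref{res}). The denominators are at most $\Lambda/q_s$ by (N3), because terminals are more than $\ell$ apart. Hence, with probability at least $c\lambda^{-k}$, the tree decomposes into independent USTs of $H$, $G_1$ and $J/\Sigma'$. We condition on this event.

With probability $\Phi$, the tree of $H$ has a path through $B_{r_0}$ between two terminals $a,b$.

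In $J$, each vertex is attached to exactly one root in $\Sigma'$. With probability at least $W_{G,Y}(t')$, two points $y,z\in Y$ have different roots $a',b'$. To see this, note that the event defining $W_{G,Y}(t')$ implies that two points of $Y$ are connected to $\Sigma'$ but are not joined by $T\cap J$. This event is decreasing, so by (T) it is most likely when $\Sigma'$ is wired.

Given $a,b,a',b'$, run Wilson's algorithm in $G_1$, rooted at $H$. Start with the endpoints of $\Pi_a$ and $\Pi_b$ in $\Sigma'$. Until it hits $\Sigma$, each walk is a simple random walk on $M$.

Take the chain $(y_i)$ of (\ref{chain}) along $\Pi_a$, directed toward $a$. By (E), (N3) and (N4), the walk from $y_i$ leaves $B(y_i,\ell')$ before hitting $y_{i+1}$ with probability at most
\[
\theta_i=\Lambda\,\cR_M(y_i,y_{i+1})/q_s\le1/2.
\]
Moreover $\sum_i\theta_i\le C$. So the walk reaches $a$ inside its corridor with probability at least $\prod_i(1-\theta_i)\ge e^{-2C}$. The same holds for the second walk, whose corridor is disjoint from the first.

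If both walks succeed, the tree path from $y$ to $z$ runs through $J$, one corridor, the path in $H$ between $a$ and $b$, the other corridor, and $J$ again. It therefore meets $B_{r_0}$. This proves (\ref{kappa}).

\smallskip\noindent\textit{Step 5: Summation.}
Take $\lambda=2^{m/k}$, and consider
\[
\EE\big[V(r_0,Kr)(\omega^1)\,\Psi_r(\omega^2)\big]=v(r_0,Kr)\,\EE\Psi_r.
\]
We remove two exceptional events.

The first is that no seam at any of the $m$ scales is usable. It has probability at most $\delta^m=K^{-31}$, and it is independent of $V(r_0,r)(\omega^1)$ and $\Psi_{Kr}(\omega^2)$. Its contribution is at most $K^{-31}\hat v(r)\,\EE\Psi_{Kr}$.

The second is that (\ref{inner}) fails in $\omega^1$ for some $u\le Kr$. We have $V(r_0,Kr)\le V(r_0,u/2)$, and the latter is independent of the boxes of $\cQ_u$. By Lemma \ref{mom} with $p=100k$, the contribution is at most
\[
C\sum_uv(r_0,u/2)\,\lambda^{-p}\min(1,u/r)^{p/4}\,\EE\Psi_{Kr}\le Cm\,2^{-100m}\,\hat v(r)\,\EE\Psi_{Kr}.
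\]
For large $m$, the two contributions together are at most $K^{-30}\hat v(r)\,\EE\Psi_{Kr}$.

On the remaining event, some seam is usable. For that seam, bound the integrand by $k\Phi(\omega^1)\Psi_{t'}(\omega^2)$, using (\ref{VPhi}). This quantity and condition (\ref{inner}) for $u\le s$ are unchanged when we pass to the joined configuration of Step 2. That configuration is nice with conditional probability at least $c_1$. By (\ref{kappa}), each seam thus contributes at most $C\lambda^k\,\EE[\kappa_{t'}\Psi_{t'}]$. There are $(2k+1)m$ seams, and $Cm\lambda^k=Cm2^m\le K$ for large $m$. This proves (\ref{glueeq}). \epf

\emph{Multiplicativity}.~We remove the error term in (\ref{glueeq}) by induction over scales, in the spirit of Kesten's separation argument \cite{Kesten87}.

\begin{proposition}\label{qm}
For $\max(r_0,r_*)\le r\le R$, we have $v(r,R)\asymp w(r,R)$ and
\begin{equation}\label{qmeq}
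v(r_0,R)\asymp v(r_0,r)\,v(r,R).
\end{equation}
\end{proposition}

\pf Fix $K$ in Proposition \ref{glue} so large that (\ref{apriori}) gives
\[
v(0,Kr_*)\ge K^{-2},\qquad v(r,Kr)\ge K^{-2},\qquad v(r,K^2r)\ge K^{-4}\qquad(r\ge1).
\]
We also take it large enough that the RSW constructions below, which have probability at least $cK^{-3/2}$ with an absolute $c$, have probability at least $K^{-2}$.

Let $\rho_j=K^{j-1}\max(r_0,r_*)$. Put $f_1=1$, and $f_j=v(r_0,\rho_j)$ for $j\ge2$. We claim that $f_{j+1}\ge K^{-6}f_j$ for all $j$. This holds for $j=1$. If it holds up to $j$, then monotonicity gives $\hat v(\rho_j)\le K^{12}f_{j+1}$. Apply (\ref{glueeq}) with $r=\rho_j$ and $\Psi_\rho=W(\rho,\rho_{j+2})$. We get
\[
f_{j+2}\ge K^{-1}(K^{-4}-K^{-18})f_{j+1}\ge K^{-6}f_{j+1},
\]
which proves the claim.

It follows that $v(r_0,r)\le\hat v(r)\le K^{18}v(r_0,Kr)$ for all $r\ge\rho_1$. Thus (\ref{glueeq}) simplifies to
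\begin{equation}\label{glue2}
\EE\max_\rho\kappa_\rho\Psi_\rho\ge K^{-1}v(r_0,Kr)\big[\EE\Psi_r-K^{-12}\,\EE\Psi_{Kr}\big].
\end{equation}

Next we show that $w(r,R)\ge K^{-6}w(Kr,R)$ for $r_*\le r\le R/K$. For $r>R/K^2$ this follows from $w(r,R)\ge K^{-4}$. For smaller $r$, use downward induction and apply (\ref{glue2}) with $(r,Kr)$ in place of $(r_0,r)$:
\[
w(r,R)\ge v(r,R)\ge K^{-5}\big[w(Kr,R)-K^{-12}w(K^2r,R)\big]\ge K^{-6}w(Kr,R).
\]

Now (\ref{glue2}) with $\Psi_\rho=W(\rho,R)$ gives $v(r_0,R)\ge c\,v(r_0,r)w(r,R)$ for $R\ge Kr$. For $R<Kr$ the same bound follows from $v(r_0,Kr)\ge c\,v(r_0,r)$. Taking $r_0=r$ shows that $v\asymp w$. Lemma \ref{sub} gives the upper bound in (\ref{qmeq}). \epf

\emph{The fractal dimension}.~To extract an exponent from (\ref{qmeq}), we need the limit of $v$ at a fixed ratio of radii, up to constants. The following lemma extends the approach of Cao \cite{Cao} to converging sequences of networks. The use of quasi-loops goes back to Schramm \cite{Schramm}.

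\begin{lemma}\label{cont}
Let finite connected networks, with their resistance metrics, converge in a common metric space to a compact set. Suppose the largest distance between neighbors tends to $0$. If $y_n\to y$ and $z_n\to z$, then the range of the LERW from $y_n$ to $z_n$ converges in law for the Hausdorff distance.
\end{lemma}

\pf All distances in this proof are resistances. By Lemma \ref{cond}(i), for large $n$ the conductance from any vertex to distance $a$ is bounded by some $\chi(a)$. So is the conductance from any ball of radius $a/4$ to the complement of the concentric ball of radius $a/2$. If $y=z$, the claim follows from (E), so assume $y\ne z$.

Stop the walk from $y_n$ at $z_n$. Let $\sigma_0=0$, and let $\sigma_{h+1}$ be the first time after $\sigma_h$ at which the walk is at distance at least $a$ from its position at $\sigma_h$. Let $N_a$ be the number of these times.

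The mean number of visits to a vertex is at most its total conductance times $\cR(y_n,z_n)$. By a last exit decomposition, the mean number of passages from a set $A$ to a set $B$ is at most $\cR(y_n,z_n)\cC(A,B)$. Summing over a finite cover by balls of radius $a/4$ gives $\EE N_a\le C(a)$.

Let $\cV_n\ni y_n,z_n$ converge pointwise to a finite $\delta$-net of the limit. Let $\xi=(\xi_i)$ be the loop erasure of the walk watched only on $\cV_n$. The watched walk is a network walk whose conductances are continuous functions of the resistances within $\cV_n$. Hence $\xi$ converges in law. It suffices to couple the LERW to lie within $17\varepsilon$ of $\xi$ with probability close to one, for any given $\varepsilon>0$, when $\delta$ is small and $n$ is large.

Cao \cite{Cao} proved the following for a finite Markov chain stopped on hitting a set. If one first erases chronologically only the loops based in a given set of states, and then erases all remaining loops, the result has the law of the ordinary loop erasure. For the set $\cV_n$, the first stage gives $\xi$ with one excursion of the walk inserted between each pair of consecutive points.

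By (E), the walk misses $\cV_n$ during $[\sigma_h,\sigma_{h+1}]$ with conditional probability at most $2\delta\chi(a)$. For fixed $a$ and small $\delta$, all excursions away from $\cV_n$ therefore have diameter at most $6a$, with high probability.

Let $12a\le\varepsilon$. Call $i<j<l$ a \emph{quasi-loop} if $\cR(\xi_i,\xi_l)\le12a$ and $\cR(\xi_i,\xi_j)\ge7\varepsilon$. If there is none and the excursions are small, the second stage erases only loops of diameter at most $16\varepsilon$, as required. It remains to show that quasi-loops are unlikely for small $a$, uniformly in the net.

Use now the times $\sigma_h$ at scale $\varepsilon$. Let $A_h$ be the loop erasure of the watched walk up to time $\sigma_h$. Mark its first point, and then successively each first point at distance at least $3\varepsilon$ from the previous mark. There are at most $N_\varepsilon+1$ marks.

Given a quasi-loop, some $\sigma_h$ falls between the last visits to $\xi_j$ and $\xi_l$. Then $A_h$ begins with $\xi_0,\dots,\xi_j$ and has a mark with index in $(i,j]$. After $\sigma_h$, the walk comes within $12a$ of the part of $A_h$ up to this mark, but never hits that part.

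For a fixed $h$ and a fixed mark, consider the first such approach. If the walk is then at distance at least $\sqrt a$ from $z_n$, it avoids that part with probability at most $12\sqrt a$, by (E). Otherwise, the walk has been within $\sqrt a+12a$ of $z_n$ before its last visits to $\xi_j$ and $\xi_l$. One of these two points is at distance at least $3\varepsilon$ from $z_n$. By (E), the probability of any such retreat from $z_n$ is at most $(\sqrt a+12a)\chi(\varepsilon)$ for small $a$. Altogether,
\[
\PP(\text{quasi-loop})\le\PP(N_\varepsilon>N)+12(N+1)^2\sqrt a+(\sqrt a+12a)\chi(\varepsilon).
\]
Choose $N$ large, then $a$ small, and then $\delta$ small. \epf

\noindent\textit{Proof of Theorem \ref{main}(c).}
Fix a continuous function $\phi$ from the plane to $[0,1]$, equal to $0$ for $|x|\le1/2$ and to $1$ for $|x|\ge3/4$. Fix a continuous $\psi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\varepsilon\le1/K$. For a cluster $\mathcal K$ of $B_n$, let $\gamma_{yz}$ be its LERW from $y$ to $z$, and put
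\[
F(\mathcal K)=\max_{y,z\in\mathcal K}\phi(y/n)\,\phi(z/n)\,E\,\psi\!\left(\frac{\operatorname{dist}(0,\gamma_{yz})}{\varepsilon n}\right),\qquad b_n(\varepsilon)=\EE\sum_{\mathcal K\text{ open}}F(\mathcal K).
\]
Here $E$ averages over the walk only.

By Lemma \ref{cont}, the expression inside the maximum converges along every convergent sequence of clusters and pairs of points. By compactness, $F$ converges along every convergent sequence of clusters. By (R) and Skorokhod's representation, the mean of $F$ on the $j$th cluster converges. Only clusters of diameter at least $n/4$ contribute, so by (P) we may sum over $j$. By color symmetry, the open clusters contribute half the sum. Thus $b(\varepsilon)=\lim_nb_n(\varepsilon)$ exists.

By (T), $F(\mathcal K)\le V(2\varepsilon n,n/4)$. Each contributing cluster crosses $A(n/4+1,n/2)$. The number of disjoint crossings of this annulus is independent of $V(2\varepsilon n,n/4)$ and has bounded mean. Therefore
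\[
b_n(\varepsilon)\le Cv(2\varepsilon n,n/4)\le Cv(\varepsilon n,n),
\]
where the last step uses (\ref{qmeq}) and (\ref{apriori}).

Conversely, take $r_0=\varepsilon n$ and $r=n/K$ in (\ref{glue2}). Let $\Psi_{Kr}=1$. For $\rho<Kr$, let $\Psi_\rho$ indicate that two sites $y,z\in\partial B_n$ are each connected to $\partial B_{\rho+1}$, but not to each other, in $B_n\setminus B_\rho$. Four alternating arms give $\EE\Psi_r\ge K^{-2}$. When $\Psi_\rho=1$, we have $W_{G,\{y,z\}}(\rho)=1$ for the open graph $G$ of $B_n$. Hence $\sum F\ge\kappa_\rho$ on this event, and $b_n(\varepsilon)\ge cv(\varepsilon n,n)$.

We conclude that $b_n(\varepsilon)\asymp v(\varepsilon n,n)$ for large $n$, with constants independent of $\varepsilon$. By (\ref{qmeq}), $b(\varepsilon\varepsilon')\asymp b(\varepsilon)b(\varepsilon')$. Subadditivity and superadditivity then give $b(\varepsilon)\asymp\varepsilon^\zeta$ for some finite $\zeta$. Define $d_f=2-\zeta$. This proves (c), the range $\varepsilon>1/K$ being covered by (\ref{apriori}). \epf

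Given $\delta>0$, choose a fixed ratio $\varepsilon$ so small that $\varepsilon^{-\delta}$ exceeds the constants in (c) and (\ref{qmeq}) combined. Iterating (\ref{qmeq}) at this ratio gives
\begin{equation}\label{power}
c_\delta(r/R)^{\zeta+\delta}\le\frac{v(0,R)}{v(0,r)}\le C_\delta(r/R)^{\zeta-\delta},\qquad1\le r\le R.
\end{equation}

The event defining $V(0,n)$ needs two disjoint open arms. So $\zeta$ is at least the backbone exponent $0.3566\ldots$ \cite{NQSZ}, and $d_f<1.644$.

For the lower bound, $A(n,4n)$ has an open crossing with probability at least $c$. The tree path between its ends, in the open graph of $B_{5n}$, contains a crossing of $A(2n,3n)$. By Aizenman and Burchard \cite{AB}, there is $c'>0$ such that all open crossings of $A(2n,3n)$ have at least $n^{1+c'}$ sites, with probability tending to one. Each site of the crossing has two disjoint tree arms to distance $n$. By (T), $n^2v(0,n)\ge cn^{1+c'}$. Hence $\zeta<1$ and $d_f>1$.

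\medskip
\emph{The total length}.~We now prove Theorem \ref{main}(a) and (b). Put $g(n)=n^2v(0,n)$. A subscript or superscript $x$ means that a quantity is centered at $x$.

\smallskip\noindent\textit{Upper bound.}
Let $d_x=\max\{0,\min(|x|/4,n-|x|-1)\}$. By (T), given the configuration, $x\in\gamma_n$ has probability at most $V_x(0,d_x)$.

The event $0\leftrightarrow\partial B_n$ requires $0\leftrightarrow\partial B_{|x|/2}$ and, if $|x|\le n/2$, also $\partial B_{2|x|}\leftrightarrow\partial B_n$. These connections do not involve $B(x,d_x)$. By one-arm quasi-multiplicativity, their joint probability is at most $C\,\PP(0\leftrightarrow\partial B_n)$. Using (\ref{power}) with $\zeta+\delta<1$, we obtain
\begin{equation}\label{upper}
S(n)\le C\sum_{x\in B_n}v(0,d_x)\le Cn\sum_{d=0}^nv(0,d)\le Cg(n).
\end{equation}

\smallskip\noindent\textit{Lower bound.}
We make independent attempts in rings $\mathbb A=\{N<|x|\le16N\}$, with $N$ large and $16N<n$. The \emph{core} of the ring is $A(2N,8N)$, and the two remaining parts are its \emph{collars}.

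An event of the sites of $\mathbb A$ is \emph{linking} if it is increasing in the collars and implies that the two collars contain open circuits around $0$ that are joined within $\mathbb A$. For a linking event $\mathcal E$,
\begin{equation}\label{link}
\PP_n(\mathcal E\mid\text{sites outside }\mathbb A)\ge\PP(\mathcal E).
\end{equation}
Indeed, the pair of connections $0\leftrightarrow\partial B_{2N-1}$ and $\partial B_{8N+1}\leftrightarrow\partial B_n$ is necessary for $0\leftrightarrow\partial B_n$, and is sufficient on $\mathcal E$. These connections do not depend on the core. Condition on the core and apply Harris' inequality in the collars.

We use two linking events. The ring is \emph{pinched} if the collars contain open circuits joined within $\mathbb A$, and one site lies on all open crossings of the core. This has probability at least $c$, by the standard second moment bound on the number of pivotal sites that follows from (P).

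For the second event, let $z=(5N,0)$, $x\in B(z,N/4)$, $r_0=0$ and $r=N/K$. Let $\Psi^x_\rho$ indicate that:
\begin{enumerate}
\item[(i)] no open crossing of the core avoids $B(x,\rho)$;
\item[(ii)] each collar contains an open circuit that is joined to a neighbor of $B(x,\rho)$ in $\mathbb A\setminus B(x,\rho)$.
\end{enumerate}
Separation of four arms and RSW give $\EE\Psi^x_r\ge K^{-2}$. Define
\[
U^-=\sum_x\max_\rho\kappa^x_\rho\Psi^x_\rho,\qquad
U^+=\sum_{x,x'}V_x(0,u/3)\,V_{x'}(0,u/3)\,W_x(2u,N),
\]
where $x,x'$ range over $B(z,N/4)$ and $u=|x-x'|$. By (\ref{glue2}), $\EE U^-\ge cg(N)$. The three factors in $U^+$ are independent, so Proposition \ref{qm} and (\ref{power}) give
\[
\EE U^+\le CN^2v(0,N)\sum_{u=0}^N(u+1)v(0,u)\le Cg(N)^2.
\]

Let $\mathcal Z$ be the number of sites of $B(z,N/4)$ on the tree path between two marked vertices, in either of two graphs. The first is the open graph of $B_n$, on the event $0\leftrightarrow\partial B_n$, with marks $0$ and the wired $\partial B_n$. The second is the open graph of the core, with its two boundaries wired separately and marked. We put $\mathcal Z=0$ if the marks are not connected. In both graphs, averaging over the tree gives
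\begin{equation}\label{PZ}
E\mathcal Z\ge U^-,\qquad E\mathcal Z^2\le U^+.
\end{equation}

The first bound holds because $\Psi^x_\rho=1$ forces $W_{G,Y}(\rho)=1$. For the second, suppose $x$ and $x'$ both lie on the path. Then $x$ has two disjoint tree arms to distance $N$, and $x'$ has two to distance $u/3$. This event is increasing, so by (T) we may replace the graph by the open graph of $B(x,N)$. The proof of Lemma \ref{sub}, with the two inner boxes $B(x,u/3)$ and $B(x',u/3)$, then gives the product in $U^+$.

The second graph shows that $(U^-)^2\le U^+$ in every configuration. By the Paley--Zygmund and Markov inequalities, there are constants for which the event
\[
\{U^-\ge cg(N),\ U^+\le Cg(N)^2\}
\]
has probability bounded below. We call the ring \emph{rich} on this event.

This event is linking. The variable $U^+$ depends only on the core, and $U^-$ is increasing in the collars. Moreover, if $\kappa^x_\rho\Psi^x_\rho>0$, the circuits in (ii) are joined within $\mathbb A$. This follows from the definition of $\kappa^x_\rho$, applied to the open graph of $\mathbb A$ with one marked point on each circuit.

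By (\ref{PZ}) and the Paley--Zygmund inequality, $\gamma_n$ visits at least $cg(N)$ sites of $B(z,N/4)$ in a rich ring, with probability at least $c$ given the configuration.

Now take the rings with $N=n/16^j$ for $2\le j\le3i+1$, and group them into $i$ consecutive triples. Call a triple \emph{good} if its middle ring is rich and the other two are pinched. By (\ref{link}), each triple is good with probability at least $c$, given the other triples.

A good triple supplies two cut vertices separating $0$ from $\partial B_n$. All visits of $\gamma_n$ to the middle ring occur between them. The UST is independent on different blocks of a graph. So, given the configuration, these portions of $\gamma_n$ are independent for different good triples. Since $g(N)\ge(N/n)^2g(n)$, we obtain
\[
\PP_n\big(|\gamma_n|<c\,16^{-6i}g(n)\big)\le(1-c)^i,
\]
provided that $n/16^{3i+1}$ is large.

For large $\lambda\le n^2$, choose $i$ with $16^{3i}\asymp\lambda^{1/4}$. This gives
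\[
\PP_n\big(|\gamma_n|<g(n)/\lambda\big)\le C\lambda^{-c}.
\]
For $\lambda>n^2$ the event is empty, and bounded $\lambda$ is absorbed in $C$.

This bound and (\ref{upper}) show that $S(n)\asymp g(n)$. Together with Markov's inequality they give (b). The ratio bounds in (a) follow from (\ref{power}). Theorem \ref{main} is proved. \epf

\emph{Summary and Discussion}.~The power law fitted in \cite{DR} for LERW on critical clusters holds on the triangular lattice, in the sense that its exponent exists. The exponent describes the typical length as well as the mean. By Theorem \ref{main}(c), it can also be read off at macroscopic scales, from the probability that the spanning tree approaches a point. It thus joins the resistance and chemical distance exponents of \cite{DMMY} as a rigorously defined exponent of the critical cluster.

The proof does not give the value of $d_f$. In particular, it does not decide whether $d_f<5/4$, or whether $d_f$ equals the optimal path exponent in strong disorder, as proposed in \cite{DR}. We have not treated the crossover for $p>p_c$ or the three-dimensional model. The special features of the triangular lattice enter through the inputs (P) and (R) and the bounds on the exponent. An extension to other planar lattices would first need the resistance limit there, and a treatment of the crossover would need its near-critical analogue.

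\end{document}
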